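\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoreme}{Theorem}
\newtheorem*{main}{Main Theorem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Hr}{\mathbf{H}}
\newcommand{\BMS}{m_{\mathrm{BMS}}}
\newcommand{\BR}{m_{\mathrm{BR}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\GG}{\Gamma\backslash G}

\title{The dichotomy of Mohammadi--Oh in all groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a Zariski-dense discrete group of isometries of a real, complex, quaternionic or octonionic hyperbolic space, with finite Bowen--Margulis--Sullivan measure and critical exponent $\delta$. Let $U$ be any non-trivial connected subgroup of the horospherical group, of homogeneous codimension $\kappa$. We prove that the Burger--Roblin measure is $U$-recurrent and $U$-ergodic if $\delta\geq\kappa$, equality included, and totally dissipative if $\delta<\kappa$. In the first case, occupation times grow like $R^{\delta-\kappa+o(1)}$.
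\end{abstract}

\section{Introduction}
\subsection{Notations}

Let $\Hr$ be a rank one symmetric space of non-compact type and dimension at least $3$, with maximal sectional curvature $-1$. Let $G$ be the identity component of its isometry group and $K$ the stabilizer of a point $o$. Choose a geodesic through $o$, call its endpoints $0$ and $\infty$, and let $A=\{a_t\}$ be the group of translations along it, at unit speed towards $\infty$. Write $M$ for the centralizer of $A$ in $K$, and $\g_j$ for the subspace of $\mathrm{Lie}(G)$ on which $\mathrm{Ad}(a_t)=e^{jt}$. We put
\[ N=\exp(\g_1\oplus\g_2),\quad N^-=\exp(\g_{-1}\oplus\g_{-2}),\quad Z=\exp\g_2,\quad P=MAN, \]
\[ p=\dim\g_1,\qquad q=\dim\g_2,\qquad D=p+2q. \]
Thus $P$ is the stabilizer of $\infty$. In the real hyperbolic case $q=0$. In the other cases $Z$ is the centre of $N$.

We write $n=\exp(n_1+n_2)$ with $n_j\in\g_j$, and use $M$-invariant Euclidean norms on the $\g_j$, scaled so that $|[X,Y]|\leq|X||Y|$. The gauge
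\[ |n|=\max(|n_1|,|n_2|^{1/2}) \]
is then subadditive. We set $B_R=\{n\in N : |n|\leq R\}$.

Let $\Gamma<G$ be discrete and torsion-free, with limit set $\Lambda$ and critical exponent $\delta$. Our hypothesis in the whole paper is that
\begin{center}
\textbf{$\Gamma$ is Zariski-dense and its Bowen--Margulis--Sullivan measure is finite.}
\end{center}
The second condition holds for all geometrically finite groups \cite{CI}.

Let $\mu$ be the Patterson--Sullivan measure seen from $o$, let $\lambda_o$ be a $K$-invariant measure on $\partial\Hr$, and let $b_\xi(x,y)=\lim_{z\to\xi}d(x,z)-d(y,z)$. In Hopf coordinates $\xi=g\cdot\infty$, $\eta=g\cdot0$, $s\in\R$, $m\in M$, the Bowen--Margulis--Sullivan (BMS) and Burger--Roblin (BR) measures on $G$ are
\begin{align*}
&e^{\delta b_\xi(o,go)+\delta b_\eta(o,go)}\dd\mu(\xi)\dd\mu(\eta)\dd s\dd m,\\
&e^{\delta b_\xi(o,go)+D b_\eta(o,go)}\dd\mu(\xi)\dd\lambda_o(\eta)\dd s\dd m .
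\end{align*}
They descend to measures $\BMS$ and $\BR$ on $\GG$. We normalize $\BMS$ to have mass $1$. The measure $\BR$ is infinite unless $\Gamma$ is a lattice.

\begin{lemma}\label{lem.known}
\begin{enumerate}
\item If $0\neq X\in\g_1$, then $[X,\g_1]=\g_2$. If $0\neq T\in\g_2$, then $[T,\g_{-1}]=\g_1$.
\item $M$ is transitive on the unit sphere of $\g_1$. If $q>1$, it is transitive on the product of the unit spheres of $\g_1$ and $\g_2$.
\item $\mu$ has no atoms, is $\Gamma$-ergodic, and is carried by the conical limit points.
\item $\BMS$ is $MA$-invariant and mixing for $A$.
\item $\BR$ is $MN$-invariant, $A$-quasi-invariant and $N$-ergodic.
\end{enumerate}
\end{lemma}
\begin{proof}
Items 1 and 2 are classical structure theory, the second being Kostant's double transitivity theorem; see \cite{CDKR}. Item 3 is in \cite[Chapter 1]{Roblin}. Items 4 and 5 are \cite[Theorems 1.1 and 1.2]{Winter}.
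\end{proof}

Let $U$ be a connected closed subgroup of $N$, with Lie algebra $\mathfrak u$. Let $V$ be the projection of $\mathfrak u$ to $\g_1$, and $W=\mathfrak u\cap\g_2$. Note that $[V,V]\subset W$. The \emph{homogeneous codimension} of $U$ is
\[ \kappa=\kappa(U)=c_1+2c_2,\qquad c_1=p-\dim V,\quad c_2=q-\dim W. \]
Equivalently, $U\cap B_R$ has Haar measure of order $R^{D-\kappa}$ for large $R$. For a function $f\geq0$ on $\GG$ we write
\[ I_Uf(x)=\int_Uf(xu)\dd u,\qquad I_Rf(x)=\int_{U\cap B_R}f(xu)\dd u. \]
We call $U$ \emph{recurrent} if $I_Uf=\infty$ almost everywhere for every positive $f\in L^1(\BR)$, and \emph{totally dissipative} if $I_Uf<\infty$ almost everywhere for every such $f$. Ergodicity of a subgroup of $N$ always refers to $\BR$.

\subsection{Background}

When $\Gamma$ is a lattice, every non-trivial $U$ is ergodic, by Moore's theorem \cite{Moore}. In infinite volume the answer depends on the sizes of $\Gamma$ and $U$. For real hyperbolic spaces the following is known.

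\begin{theoreme}[Mohammadi--Oh \cite{MO}, Maucourant--Schapira \cite{MS}]
Suppose that $\Hr$ is real hyperbolic. If $\delta>\dim N-\dim U$, then $U$ is recurrent and ergodic. If $\delta<\dim N-\dim U$, then $U$ is totally dissipative.
\end{theoreme}

Mohammadi and Oh proved the first statement for convex-cocompact groups, and the general form is due to Maucourant and Schapira. On the borderline there is a partial result.

\begin{theoreme}[Dufloux \cite{Duf}]
Suppose that $\Hr$ is real hyperbolic, that $\Gamma$ is convex-cocompact, and that $\delta=\dim N-\dim U$ with $U$ non-trivial. Then $U$ is recurrent.
\end{theoreme}

Dufloux leaves open whether $U$ is then ergodic. He also bounds the lower growth exponent of occupation times from above, and asks whether the corresponding lower limit is a limit.

These proofs use the projection theorems of Marstrand and of Besicovitch--Federer. The theorems apply because $M$ moves $U$ through the whole Grassmannian of $N$. This fails in the other rank one spaces. For instance $M$ normalizes $Z$, so there is only one projection along $Z$; its role for complex hyperbolic groups is studied in \cite{DufH}. We know of no earlier ergodicity criterion for proper subgroups of a non-abelian $N$. We give the complete answer.

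\begin{main}
Let $U$ be a non-trivial connected closed subgroup of $N$.
\begin{enumerate}
\item If $\delta\geq\kappa(U)$, then $U$ is recurrent and ergodic. Moreover, for every non-negative $f\in L^1(\BR)$ with positive integral,
\[ \lim_{R\to\infty}\frac{\log I_Rf(x)}{\log R}=\delta-\kappa(U)\qquad\text{for $\BR$-almost every }x. \]
\item If $\delta<\kappa(U)$, then $U$ is totally dissipative. In particular almost every $U$-orbit leaves every compact set, and $U$ is not ergodic.
\end{enumerate}
\end{main}

The table gives the condition for ergodicity in the main examples.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
$\Hr$ & $(p,q)$ & $U\simeq\R$, $U\not\subset Z$ & $U\simeq\R$, $U\subset Z$ & $U=Z$\\ \hline
$\Hr^{n+1}_{\mathbb R}$ & $(n,0)$ & $\delta\geq n-1$ & -- & --\\
$\Hr^{n+1}_{\mathbb C}$ & $(2n,1)$ & $\delta\geq2n+1$ & $\delta\geq2n$ & $\delta\geq2n$\\
$\Hr^{n+1}_{\mathbb H}$ & $(4n,3)$ & $\delta\geq4n+5$ & $\delta\geq4n+4$ & $\delta\geq4n$\\
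$\Hr^{2}_{\mathbb O}$ & $(8,7)$ & $\delta\geq21$ & $\delta\geq20$ & $\delta\geq8$\\ \hline
\end{tabular}
\end{center}
In the last two rows, Corlette's gap theorem \cite{Corlette} then shows that a one-parameter group not contained in $Z$ is recurrent only if $\Gamma$ is a lattice. In the real case the theorem answers Dufloux's question on ergodicity. (The abstract of the journal version of \cite{MO} gives $\delta>1$ as necessary and sufficient in $\Hr^3_{\mathbb R}$, while the arXiv version asserts only sufficiency. For Zariski-dense groups, $\delta=1$ lies on the ergodic side.)

The proof has four parts.

First, we show that $U$ is either ergodic or totally dissipative. For $Z$ we use the polynomial divergence of nearby orbits, an idea of Ratner \cite{Ratner} and Margulis that also underlies \cite{MO}. We need only one long return at a time, so the window theorem of \cite{MO} is not required. For the other subgroups we use a pointwise form of Mautner's phenomenon.

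Second, a comparison of volumes in $N$ rules out dissipativity if $\delta>\kappa$. If $\delta=\kappa$, it shows that dissipativity would give the conditional measures of $\BMS$ projections of bounded density along $U$.

Third, we exclude such projections. As in \cite{Duf}, they would have to be Lebesgue measures. Dufloux concludes with the Besicovitch--Federer theorem. In the cases where rotations do not help, we show instead that a certain eigenfunction of the Casimir operator would be constant on a set of positive BR measure, although its eigenvalue $\delta(\delta-D)$ is not zero.

Finally, for $\delta<\kappa$ we bound the expected number of returns. The first part gives sharp estimates for the mass of tubes around $Z$, through a telescoping argument in the style of Ledrappier--Young \cite{LY}. We combine these with a Fourier estimate modelled on Falconer's estimate for distance sets \cite{Falconer}.

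We write $|Q|$ for the Lebesgue measure of $Q$, and $\ll$ for an inequality up to a constant factor. A family of sets \emph{exhausts} a measure if it contains an increasing sequence whose union has full measure.

\section{Proof of the main theorem}
\subsection{Preliminary setup}

We identify $N$ with $\partial\Hr\setminus\{\infty\}$ through $n\mapsto n\cdot0$. Then $M$ and $A$ act on $N$ by conjugation, and $|a_t\cdot n|=e^t|n|$. If $h\in G$ and $h\cdot n\neq\infty$, then $hn\in(h\cdot n)Ma_tN^-$ for a unique $t$, and we put $|h'(n)|=e^t$.

For $g\in G$, define a Radon measure on $N$ by
\[ \mathrm d\sigma_g(n)=e^{\delta b_{g\cdot n}(o,gno)}\dd\mu(g\cdot n). \]
It depends continuously on $g$, and only on $x=\Gamma g$. Its support is $\Lambda_g=\{n : g\cdot n\in\Lambda\}$. The definition gives
\begin{equation}\label{eq.conf}
\sigma_g=h_*\big(|h'|^\delta\sigma_{gh}\big),\qquad\text{in particular}\quad\sigma_g(a_t\cdot Q)=e^{\delta t}\sigma_{ga_t}(Q).
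\end{equation}
For a suitable normalization of $\lambda_o$, the BMS and BR measures on $G$ are obtained by integrating the measures $\sigma_g$ and $\mathrm dn$ on the leaves $gN$ against one and the same measure on $G/N$. Fubini's theorem on the leaves gives, for Borel $F\geq0$,
\begin{align}
\iint F(x,n)\dd\sigma_x(n)\dd\BMS(x)&=\iint F(xn,n^{-1})\dd\sigma_x(n)\dd\BMS(x),\label{eq.mt1}\\
\iint F(x,n)\dd n\dd\BMS(x)&=\iint F(xn,n^{-1})\dd\sigma_x(n)\dd\BR(x).\label{eq.mt2}
\end{align}
In particular $\int\sigma_x(\varphi)\dd\BR(x)=\int\varphi\dd n$. An $N$-invariant set is $\BMS$-null if and only if it is $\BR$-null. A property that holds $\BMS$-almost everywhere holds at $xn$ for $\BMS$-almost every $x$ and $\sigma_x$-almost every $n$, and conversely.

For $E\subset\GG$, we denote by $\sigma^E_x$ the restriction of $\sigma_x$ to $\{n : xn\in E\}$.

\begin{lemma}\label{lem.basic}
\begin{enumerate}
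\item For almost every $x$, with respect to either measure, $\sigma_x(B_R)=R^{\delta+o(1)}$ as $R\to\infty$.
\item Non-empty open subsets of $\Lambda$ are Zariski-dense in $\partial\Hr$.
\item Let $y\cdot\infty\in\Lambda$. The vectors $Y_1\in\g_{-1}$ such that $y\exp(Y_1+Y_2)\cdot\infty\in\Lambda$ for some $Y_2\in\g_{-2}$ generate a dense subgroup of $\g_{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $f(x)=\log\sigma_x(B_1)$. By \eqref{eq.conf}, $f(xa_1)-f(x)\geq-\delta$. So $f(xa_k)/k$ has a limit in $[-\delta,\infty]$ almost surely, by Birkhoff's theorem. By recurrence the limit is $0$. This gives the claim for $\BMS$, and the claim is $N$-invariant.

2. The open set contains a neighbourhood $O$ in $\Lambda$ of the attracting point of a loxodromic $\gamma\in\Gamma$, with $\gamma O\subset O$. The Zariski closure of $O$ is mapped into itself by $\gamma$, hence onto itself. It therefore contains $\Lambda$, which is Zariski-dense because $\Gamma$ is.

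3. By item 2, those $Y_1$ that lie in any given neighbourhood of $0$ span $\g_{-1}$. A closed subgroup containing them is thus all of $\g_{-1}$.
\end{proof}

The next lemma is the usual density argument of Sullivan \cite{Sullivan}.

\begin{lemma}\label{lem.density}
Let $L\subset\partial\Hr$ be Borel and $r>0$. For $\mu$-almost every $\xi\in L$, we have $\mu(\partial\Hr\setminus\gamma^{-1}L)\to0$ as $\gamma\to\infty$ in $\Gamma$ subject to $d(\gamma o,[o,\xi))\leq r$.
\end{lemma}
\begin{proof}
Fix a large $R\geq r$ and let $O_\gamma=\{\xi : d(\gamma o,[o,\xi))\leq R\}$. The shadow lemma and Vitali's covering argument show that, for almost every $\xi\in L$, the ratio $\mu(O_\gamma\setminus L)/\mu(O_\gamma)$ tends to $0$ as $\gamma\to\infty$ with $\xi\in O_\gamma$; see \cite[Chapter 1]{Roblin}. On $O_\gamma$, the Radon--Nikodym derivative of $\gamma^{-1}$ is constant up to a factor depending only on $R$. Hence $\mu(\gamma^{-1}(O_\gamma\setminus L))\to0$.

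As $R\to\infty$, the diameter of the complement of $\gamma^{-1}O_\gamma$ tends to $0$ uniformly in $\gamma$. So does its measure, since $\mu$ has no atoms.
\end{proof}

We will use it together with the following remark: if $\mu(\partial\Hr\setminus L_k)\to0$, then every point of $\Lambda$ is a limit of points $\xi_k\in L_k$.

\begin{lemma}\label{lem.smooth}
If $\Phi$ is a smooth function on $G$, then all derivatives of $\Phi$ vanish at BR-almost every point of $\{\Phi=0\}$.
\end{lemma}
\begin{proof}
By induction it suffices to treat first derivatives. In a chart $g=g_0\nu h$ with $\nu\in N^-$ and $h\in P$, the BR measure is equivalent to the product of $\mu$ and a Haar measure of $P$. The derivatives in $h$ vanish almost everywhere on $\{\Phi=0\}$ by Lebesgue's density theorem.

Now fix $h$, and put $F(\nu)=\Phi(g_0\nu h)$ and $L=\{g_0\nu\cdot\infty : F(\nu)=0\}$. Almost every point $g_0\nu\cdot\infty$ of $L$ is conical and satisfies Lemma~\ref{lem.density} for all $r$. For such a point there are $t_k\to\infty$ and $\beta_k\in\Gamma$ with
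\[ \beta_k^{-1}g_0\nu a_{t_k}\to y,\qquad y\cdot\infty\in\Lambda,\qquad\mu(\partial\Hr\setminus\beta_k^{-1}L)\to0. \]
Let $\nu'=\exp(Y_1+Y_2)$ satisfy $y\nu'\cdot\infty\in\Lambda$. By the remark above there are $\nu'_k\to\nu'$ with $F(\nu a_{t_k}\nu'_ka_{-t_k})=0$. Since $a_{t_k}\nu'_ka_{-t_k}=\exp(e^{-t_k}(Y_1+o(1)))$, the left-invariant derivative $Y_1F$ vanishes at $\nu$.

These $Y_1$ span $\g_{-1}$. So $YF=0$ almost everywhere on $\{F=0\}$ for every $Y\in\g_{-1}$. Applying this to the functions $YF$ gives the same for $[\g_{-1},\g_{-1}]=\g_{-2}$.
\end{proof}

We finally recall the Hopf decomposition. Let $f>0$ be $\BR$-integrable and put $\mathcal D_U=\{I_Uf<\infty\}$. If $h\geq0$ is Borel and $Y=\{I_Uh\leq C\}$, then $\int_Yh\,I_Uf=\int_Yf\,I_Uh<\infty$. Hence
\begin{equation}\label{eq.hopf}
\{h>0\}\cap\{I_Uh<\infty\}\subset\mathcal D_U\quad\text{up to a $\BR$-null set.}
\end{equation}
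So $\mathcal D_U$ does not depend on $f$, up to null sets, and it is invariant under the normalizer of $U$ in $N$. By $N$-ergodicity, a normal subgroup of $N$ is either recurrent or totally dissipative. By Fubini's theorem, closed subgroups of a totally dissipative group are totally dissipative.

\subsection{The action of the centre}

In this paragraph $q>0$. We first show that if $Z$ is not ergodic, then distant typical points of a horosphere are far from lying on a common $Z$-orbit.

\begin{proposition}\label{prop.Znon}
Suppose that $Z$ is not ergodic, and let $0<\eps<1$. Then $\BMS$ is exhausted by $M$-invariant sets $E$ for which
\[ \{n\in N : En\cap E\neq\emptyset,\ |n_1|\leq|n|^{1-\eps}\} \]
is bounded. In particular $Z$ is totally dissipative.
\end{proposition}
\begin{proof}
Take a bounded $Z$-invariant Borel function that is not almost everywhere constant. Convolve it on the right with a continuous bump function on $P$, supported near the identity. Since $Z$ is normal in $P$, we obtain a function $f$ with the same properties that is also continuous along $P$-orbits. We regard $f$ as a function on $G$.

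The set of $\xi$ such that $f$ is right $N$-invariant on $\{g : g\cdot\infty=\xi\}$ is $\Gamma$-invariant. It is not $\mu$-conull, because $N$ is ergodic, so it is null. By Lusin's theorem there is a compact $L\subset\Lambda$, disjoint from this set and of nearly full measure, such that $f$ is continuous on $\{g : g\cdot\infty\in L\}$. By Egorov's theorem there is a compact $L_1\subset L$, of nearly full measure, on which the convergence in Lemma~\ref{lem.density} is uniform for each $r$. We can make these choices so that there is a compact right $M$-invariant set $\tilde F\subset\{g : g\cdot\infty\in L_1\}$ whose image $F\subset\GG$ satisfies $\BMS(F)>0.9$.

\smallskip
\emph{Claim. The elements $n\in N$ for which there exist $x$ and $\tau$ with}
\[ x,\ xn,\ xa_\tau\in F,\qquad|n_1|\leq1,\qquad\big|\tau-\log|n_2|\big|\leq2 \]
\emph{form a bounded set.}

\smallskip
Otherwise there are such $n_k\to\infty$ and $\tau_k\to\infty$, and elements $g_k,g'_k,y_k\in\tilde F$ and $\gamma_k,\beta_k\in\Gamma$, with
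\[ g_kn_k=\gamma_kg'_k,\qquad g_ka_{\tau_k}=\beta_ky_k. \]
Write $n_k=z_kb_k$, where $b_k\in\exp\g_1$ and $z_k=\exp(e^{\tau_k}T_k)\in Z$. We may assume that $g_k,g'_k,y_k,b_k,T_k$ converge to $g,g',y,b,T$. Here $T\neq0$ and $y\cdot\infty\in\Lambda$.

The points $\beta_ko$ go to infinity within bounded distance of the rays $[o,g_k\cdot\infty)$. We also have
\[ \gamma_k^{-1}\beta_ky_k=g'_ka_{\tau_k}\,(a_{-\tau_k}n_k^{-1}a_{\tau_k}), \]
and the last factor tends to the identity. So the points $\gamma_k^{-1}\beta_ko$ go to infinity within bounded distance of the rays $[o,g'_k\cdot\infty)$. By the choice of $L_1$,
\[ \mu\big(\partial\Hr\setminus\beta_k^{-1}(L\cap\gamma_kL)\big)\to0. \]

Let $\nu=\exp(Y_1+Y_2)\in N^-$ satisfy $y\nu\cdot\infty\in\Lambda$. There are then $\nu_k\to\nu$ such that $\tilde\nu_k=a_{\tau_k}\nu_ka_{-\tau_k}$ satisfies $g_k\tilde\nu_k\cdot\infty\in L\cap\gamma_kL$. The two components of $\log\tilde\nu_k$ are $e^{-\tau_k}(Y_1+o(1))$ and $e^{-2\tau_k}(Y_2+o(1))$. Expanding $\mathrm{Ad}(z_k^{-1})$ gives
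\[ z_k^{-1}\tilde\nu_kz_k\to v=\exp\big(-[T,Y_1]+\tfrac12[T,[T,Y_2]]\big)\in N. \]
For every $h\in P$, invariance under $Z$ and $\Gamma$ gives
\[ f(g_k\tilde\nu_kh)=f(g_k\tilde\nu_kz_kh)=f(g'_kb_k^{-1}\,z_k^{-1}\tilde\nu_kz_k\,h). \]
The first and last arguments send $\infty$ into $L$. We may therefore pass to the limit, and get $f(gh)=f(g'b^{-1}vh)$.

The left side does not depend on $\nu$, and $\nu$ may be the identity. So the continuous function $h\mapsto f(g'b^{-1}h)$ on $P$ is left invariant under all these $v$, as well as under $Z$. By Lemmas \ref{lem.known}.1 and \ref{lem.basic}.3 it is left $N$-invariant. Since $N$ is normal in $P$, it is right $N$-invariant. This contradicts $g'\cdot\infty\in L$ and proves the claim.

\smallskip
Let $E$ be the set of $x$ such that, for all integers $t\geq t_0$, the proportion of $j\in\{0,\dots,t-1\}$ with $xa_j\in F$ is within $\eps/1000$ of $\BMS(F)$. These sets are $M$-invariant and exhaust $\BMS$ as $t_0\to\infty$.

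Suppose that $x,xn\in E$, that $|n_1|\leq|n|^{1-\eps}$, and that $e^t\leq|n|\leq e^{t+1}$ for a large integer $t$. Each of the three conditions
\[ xa_s\in F,\qquad xna_s\in F,\qquad xa_{2t-s}\in F \]
holds for more than $80\%$ of the integers $s\in[(1-\eps/2)t,(1-\eps/4)t]$. Choose $s$ satisfying all three, and put $n'=a_{-s}\cdot n$. Then $|n'_1|\leq1$, and $\log|n'_2|$ is within $2$ of $\tau=2(t-s)\geq\eps t/2$. The claim, applied to $xa_s$, $n'$ and $\tau$, bounds $t$.

Finally let $h(x)=\sigma^E_x(B_r)$. What we have proved shows that $I_Zh<\infty$ on $\{h>0\}$. These sets exhaust $\BR$ as $E$ and $r$ increase. By \eqref{eq.hopf}, $Z$ is totally dissipative.
\end{proof}

In the ergodic case we use Hochman's ratio ergodic theorem \cite{Hochman}. It says that for a free ergodic measure-preserving action of $\R^q$ on a $\sigma$-finite space, and integrable $h_1,h_2\geq0$ with $\int h_1>0$, the ratio of the orbital integrals of $h_2$ and $h_1$ over large Euclidean balls tends almost everywhere to $\int h_2/\int h_1$. The action of $Z$ is free almost everywhere, because there are only countably many parabolic fixed points.

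\begin{proposition}\label{prop.Zerg}
Suppose that $Z$ is ergodic. Then $\delta\geq p$, and for $\BMS$-almost every $x$,
\[ \sigma_x\{n\in B_R : |n_1|\leq r\}\leq R^{\delta+o(1)}(r/R)^p \]
as $R\to\infty$, uniformly in $1\leq r\leq R$.
\end{proposition}
\begin{proof}
For integers $0\leq s\leq t$ and $k\geq1$, put
\[ \mathcal T(s,t)=\{n : |n_1|\leq e^s,\ |n_2|\leq e^{2s}+e^{2t}\},\qquad
f_k(x)=\log\frac{\sigma_x(\mathcal T(1,k))}{\sigma_x(\mathcal T(0,k))}\geq0. \]
We first show that $\liminf_kf_k\geq p$ almost surely. Fix a small $\eta>0$ and a probability density $\chi$ on the unit ball of $\g_2$. With $r_1=1+\eta$ and $r_2=e-\eta$, let
\[ h_i(x)=\int_{|n_1|\leq r_i}\chi(n_2)\dd\sigma_x(n). \]
By \eqref{eq.mt2}, the $\BR$-integrals of $h_2$ and $h_1$ have ratio $(r_2/r_1)^p$. Again by \eqref{eq.mt2}, for $\BMS$-almost every $x$ there is $b\in B_\eta$ such that the ratio ergodic theorem holds at $xb$. Integrating over the ball $|T|\leq e^{2k}+3$ of $\g_2$, we have
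\[ \int h_1(xb\exp T)\dd T\geq\sigma_x(\mathcal T(0,k)),\qquad\int h_2(xb\exp T)\dd T\leq\sigma_x(\mathcal T(1,k)). \]
Thus $\liminf f_k(x)\geq p\log(r_2/r_1)$, and we let $\eta\to0$.

Given a small $\eps>0$, choose $k_0$ so that the set $F$ where $f_k\geq p-\eps$ for all $k\geq k_0$ has measure greater than $1-\eps$. For almost every $x$ and large $t$, at most $\eps t$ integers $j\in[0,t]$ have $xa_j\notin F$. By \eqref{eq.conf},
\[ \log\frac{\sigma_x(\mathcal T(t,t))}{\sigma_x(\mathcal T(s,t))}=\sum_{j=s}^{t-1}f_{t-j}(xa_j)\geq(p-\eps)(t-s-k_0-\eps t) \]
for all $0\leq s\leq t$. Since $\sigma_x(\mathcal T(t,t))=e^{(\delta+o(1))t}$, the estimate follows. For $r=1$ it gives $0<\sigma_x(B_1)\leq R^{\delta-p+o(1)}$, so $\delta\geq p$.
\end{proof}

\subsection{Recurrence implies ergodicity}

\begin{lemma}\label{lem.mautner}
Consider the following three situations.
\begin{itemize}
\item[(a)] $q>0$, $V\neq0$, and $U\cap Z$ is totally dissipative. Put $N'=Z$.
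\item[(b)] $Z\subsetneq U$, and $Z$ is totally dissipative (for instance trivial). Put $N'=N$.
\item[(c)] $U\subsetneq Z$ is non-trivial. Put $N'=Z$.
\end{itemize}
In each of them, a bounded $U$-invariant function $f$ is $N'$-invariant almost everywhere outside $\mathcal D_U$.
\end{lemma}
\begin{proof}
Put $(J,i)=(N,1)$ in case (a), $(M,1)$ in case (b), and $(M,2)$ in case (c). The group $N'$ normalizes $U$. After convolving with an approximate identity on $N'$, we may assume that the functions $f_x:n\mapsto f(xn)$ are continuous on $N'$.

By Lusin's theorem, the set where $f_x$ is not constant is covered, up to a null set, by countably many compact subsets $C$ on which $x\mapsto f_x\in C(N')$ is continuous. The measure $\BR$ is $J$-invariant. By the theorems of Lebesgue and Egorov, $C$ is in turn covered, up to a null set, by countably many subsets $C'$ with the following property. The proportion of $j$ in the Riemannian $r$-ball of $J$ with $xj\in C$ tends to $1$ as $r\to0$, uniformly in $x\in C'$.

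We claim that $|u_i|$ is bounded on $\{u\in U : C'u\cap C'\neq\emptyset\}$. Otherwise there are $x_k,x_ku_k\in C'$ with $R_k=|(u_k)_i|\to\infty$. We may assume that $x_k\to x$, $x_ku_k\to x'$ and $(u_k)_i/R_k\to\hat u$.

Given $\Theta\in\mathrm{Lie}(J)$, the choice of $C'$ provides $\Theta_k\to\Theta$ such that $j_k=\exp(\Theta_k/R_k)$ satisfies both $x_kj_k\in C$ and $x_ku_kj_k\in C$. The commutator $v_k=j_k^{-1}u_k^{-1}j_ku_k$ lies in $N'$, and for $n\in N'$,
\[ f(x_kj_kn)=f(x_kj_ku_kn)=f(x_ku_kj_k\,v_kn). \]
Moreover $v_k\to\exp[\Theta,\hat u]$. In case (b) this convergence is modulo $Z$, which suffices because $f$ is then $Z$-invariant. In the limit,
\[ f_x(n)=f_{x'}(\exp[\Theta,\hat u]\,n)\qquad\text{for all }\Theta. \]
In case (a), the vectors $[\Theta,\hat u]$ fill $\g_2$. In cases (b) and (c), they fill the orthogonal complement of $\hat u$ in $\g_i$ by Lemma~\ref{lem.known}.2, and $f_{x'}$ is also invariant under $\exp(\R\hat u)\subset U$. So $f_{x'}$ is constant, which contradicts $x'\in C$.

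It remains to see that $I_U\one_{C'}<\infty$ almost everywhere on $C'$, since then $C'\subset\mathcal D_U$ by \eqref{eq.hopf}. In case (c) this is immediate from the claim. In the other cases, the claim gives $I_U\one_{C'}\leq I_{U\cap Z}h$ on $C'$, where $h$ is the integral of translates of $\one_{C'}$ over a bounded transversal to $U\cap Z$ in $U$. This $h$ is integrable, and $U\cap Z$ is totally dissipative.
\end{proof}

\begin{proposition}\label{prop.dich}
If $U$ is not totally dissipative, then it is recurrent and ergodic.
\end{proposition}
\begin{proof}
It is enough to prove ergodicity, since $\mathcal D_U$ is $U$-invariant.

Suppose that $U\cap Z$ is not totally dissipative. It is normal in $N$, hence recurrent. The group $Z$ is not totally dissipative either, so it is ergodic by Proposition~\ref{prop.Znon}. By case (c) of the lemma, $U\cap Z$ is ergodic, and so is $U$.

Suppose now that $U\cap Z$ is totally dissipative. Then $V\neq0$, and the normal subgroup $UZ$ is recurrent. It is also ergodic: either $Z$ is already ergodic, or case (b) applies to $UZ$ and we use the ergodicity of $N$. If $q=0$ we are done. Otherwise, $\mathcal D_U$ is $UZ$-invariant and hence null. By case (a), every bounded $U$-invariant function is $UZ$-invariant, and so it is constant.
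\end{proof}

\subsection{Projections of the conditional measures}

There is a linear map $\ell:V\to W^\perp$ such that $\mathfrak u=\{X+\ell X+T : X\in V,\ T\in W\}$. Let $\s=V^\perp\oplus W^\perp\subset\g_1\oplus\g_2$. Every $n\in N$ can be written uniquely as $\exp(v)u$ with $v\in\s$ and $u\in U$, and we normalize Haar measures so that $\mathrm dn=\mathrm dv\dd u$. If $n_1=X+X^\perp\in V\oplus V^\perp$, then $v$ equals
\begin{equation}\label{eq.pi}
\pi_U(n)=X^\perp+\mathrm{pr}_{W^\perp}\big(n_2-\tfrac12[X^\perp,X]\big)-\ell X .
\end{equation}
We write $\pi$ for the same map with $\ell=0$. It is the projection attached to the subgroup $\exp(V\oplus W)$, which is normalized by $A$ and has the same homogeneous codimension $\kappa$. The dilation $a_t$ multiplies Lebesgue measure on $\s$ by $e^{\kappa t}$.

\begin{proposition}\label{prop.pack}
Suppose that $U$ is totally dissipative and that $\delta\geq\kappa$. Then $\delta=\kappa$, and there is a constant $C$ such that
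\begin{equation}\label{eq.bounded}
\pi_*\sigma_g\leq C\,\Leb\qquad\text{whenever }g\cdot\infty\in\Lambda.
\end{equation}
\end{proposition}
\begin{proof}
The function $h(x)=\sigma_x(B_1)$ is $\BR$-integrable. Choose $C_0$ so that the $U$-invariant set $Y=\{I_Uh\leq C_0\}$ satisfies $\int_Yh\dd\BR>0$. Put $H(x)=|\{b\in B_1 : xb\in Y\}|$. By \eqref{eq.mt2}, $\int H\dd\BMS>0$.

For any $x'$ and any compact $Q'\subset N$, Fubini's theorem gives
\[ \int_{Q'}H(x'n)\dd\sigma_{x'}(n)\leq\int_{Q'B_1}(\one_Yh)(x'n)\dd n\leq C_0\,|\pi_U(Q'B_1)|. \]
Take $x'=xa_{-t}$ and $Q'=a_t\cdot Q$ with $Q$ compact. Conjugating $\pi_U$ by the dilation replaces $\ell$ by $e^{-t}\ell$ in \eqref{eq.pi}. Therefore, as $t\to\infty$,
\[ e^{\delta t}\int_QH(xna_{-t})\dd\sigma_x(n)\leq C_0\,e^{\kappa t}\big(|\pi(Q)|+o(1)\big). \]
For almost every $x$ and all $Q$, the Ces\`aro averages in $t$ of the integral on the left tend to $\sigma_x(Q)\int H\dd\BMS$, by Birkhoff's theorem.

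If $\delta>\kappa$ we get $\sigma_x=0$, which is absurd. So $\delta=\kappa$ and $\sigma_x(Q)\leq C|\pi(Q)|$ for all compact $Q$. This means that $\pi_*\sigma_x\leq C\,\Leb$. This condition on $x$ is $N$-invariant and closed, so it holds on the support of $\BR$.
\end{proof}

\begin{corollary}\label{cor.super}
If $\delta>\kappa(U)$, then $U$ is recurrent and ergodic.
\end{corollary}
\begin{proof}
Combine Propositions \ref{prop.pack} and \ref{prop.dich}.
\end{proof}

\subsection{The case of equality}

\begin{proposition}\label{prop.crit}
If $U$ is non-trivial and $\delta=\kappa(U)$, then $U$ is recurrent and ergodic.
\end{proposition}

By Propositions \ref{prop.dich} and \ref{prop.pack}, it suffices to show that \eqref{eq.bounded} is impossible. That condition involves only $V$ and $W$. So in the rest of this paragraph we assume that
\[ U=\exp(V\oplus W)\text{ is non-trivial},\qquad\delta=\kappa,\qquad\eqref{eq.bounded}\text{ holds}, \]
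and we look for a contradiction. On $\s$ we use the norm $\|v\|=\max(|v_1|,|v_2|)$, and we denote its closed balls by $Q_r$. Rotations dispose of most cases.

\begin{lemma}\label{lem.mixed}
We have $q>0$, and either $V=0$ or $W=0$.
\end{lemma}
\begin{proof}
Suppose not. Let $k(n)$ be the Haar probability of $\{m\in M : \pi(m\cdot n)\in Q_1\}$. Averaging \eqref{eq.bounded} over $M$ gives $\int k\dd\sigma_x<\infty$ for $\BMS$-almost every $x$.

Put $j=1$ if $q=0$ and $j=2$ otherwise, and let $O=\{n\in B_1 : |n_j|\geq\eta\}$. By Lemma~\ref{lem.basic}.2, we can fix $\eta>0$ such that $\sigma_x(O)\geq\eta$ on a set of positive measure. We claim that $k\gg e^{-\kappa t}$ on $a_t\cdot O$ for large $t$.

Since $V\neq0$, the first component of $m\cdot n$ lies within distance $1$ of $V$ with probability $\gg e^{-c_1t}$. This proves the claim if $c_2=0$. If $c_2>0$, then $q>1$, because $W\neq0$. The second component of $m\cdot n$ is then independent of the first, and it is uniform on a sphere of radius comparable to $e^{2t}$. By \eqref{eq.pi}, its projection to $W^\perp$ must fall in a unit ball whose centre has norm $O(e^t)$. Since $W\neq0$, this has probability $\gg e^{-2c_2t}$. The claim follows.

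For almost every $x$ there are arbitrarily large $t$ with $\sigma_x(a_t\cdot O)\geq\eta e^{\delta t}$. Along a sparse enough sequence of them, the sets $a_t\cdot O$ are disjoint. As $\delta=\kappa$, we get $\int k\dd\sigma_x=\infty$, a contradiction.
\end{proof}

From now on $q>0$, and $\mathfrak u$ is an abelian subalgebra contained in $\g_1$ or in $\g_2$.

\begin{lemma}\label{lem.leb}
There is $c>0$ such that $\pi_*\sigma_g=c\,\Leb$ for BR-almost every $g$, and $\pi_*\sigma_g\leq c\,\Leb$ whenever $g\cdot\infty\in\Lambda$.
\end{lemma}
\begin{proof}
Integrate the right translates of $\BMS$ over $U$. On the leaf $gN$, the resulting measure is $\pi_*\sigma_g\otimes\mathrm du$. By \eqref{eq.bounded}, this measure equals $\rho\,\BR$ for a bounded $U$-invariant function $\rho$, and
\[ \pi_*\sigma_g=\rho(g\exp v)\dd v\qquad\text{for almost every }g. \]
By \eqref{eq.conf} and the equality $\delta=\kappa$, the function $\rho$ is also $A$-invariant. We choose a version that is $AU$-invariant everywhere.

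By construction, a $U$-invariant set of zero $\rho\,\BR$-measure is $\BMS$-null. This applies to $\{\rho=0\}$. By $A$-ergodicity, $\rho$ therefore equals a constant $c>0$ at $\BMS$-almost every point.

Let $U'=N$ if $U=Z$, and $U'=UZ$ otherwise. This group commutes with $U$ and is normalized by $A$. It is ergodic by Corollary~\ref{cor.super}, since $\kappa(U')<\kappa$. By Lebesgue's differentiation theorem on $U'$, the average of $|\rho(xu')-\rho(x)|$ over $u'\in U'\cap B_r$ tends to $0$ as $r\to0$, for $\BR$-almost every $x$. This property of $x$ is $U$-invariant, so it also holds $\BMS$-almost everywhere.

Put $j(x)=\int_{U'\cap B_1}|\rho(xu')-c|\dd u'$. We have just shown that $j(xa_{-t})\to0$ as $t\to\infty$, for $\BMS$-almost every $x$. Since $\BMS$ is $A$-invariant and $j$ is bounded, $j=0$ almost surely. Applying this at the points $xa_k$, we see that the $U'$-invariant set
\[ \{x : \rho(xu')=c\text{ for almost every }u'\in U'\} \]
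is $\BMS$-conull. It is then not $\BR$-null, and so it is $\BR$-conull. Hence $\rho=c$ almost everywhere for $\BR$. The second assertion follows because the inequality is a closed condition.
\end{proof}

We next show that $\pi$ is proper on the whole support $\Lambda_g$. Let $w$ be the geodesic symmetry at $o$. It belongs to $G$ because $q>0$. It exchanges $0$ and $\infty$, satisfies $wa_t=a_{-t}w$, and preserves $\BMS$ under right translation.

For a non-zero $X$ in $\g_1$ or in $\g_2$, the circle $\exp(\R X)\cup\{\infty\}$ bounds a totally geodesic plane through $o$, so it is preserved by $w$. Hence the sphere
\[ S=U\cup\{\infty\}\subset\partial\Hr \]
is invariant under both $U$ and $w$.

Say that $y\in G$ is \emph{$(\eps,r)$-full} if $y\cdot\infty\in\Lambda$ and
\[ \sigma_y(B_\eps\cap\pi^{-1}Q_r)\geq(1-\eps)\,c\,|Q_r|. \]
By Lemma~\ref{lem.leb} we then have, for every Borel $Q\subset Q_r$,
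\begin{equation}\label{eq.full}
\sigma_y(B_\eps\cap\pi^{-1}Q)\geq c|Q|-\eps c|Q_r|.
\end{equation}
The idea of the next lemma is that two full pieces of $\Lambda$ along $yS$, seen from a third limit point near $yS$, would project with density $2c$.

\begin{lemma}\label{lem.three}
There is $\eps>0$ with the following property. If $r\leq\eps$ and both $y$ and $yw$ are $(\eps,r)$-full, then no $n\in\Lambda_y$ satisfies $1\leq|n|\leq e$ and $\|\pi(n)\|\leq\eps r$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $y_k,r_k,n_k$ with $\eps_k\to0$. Write $n_k=\exp(v_k)u_k$, so that $\|v_k\|=o(r_k)$. We may assume that $u_k$ converges to a non-trivial $u\in U$. Put $g_k=y_kn_kw$. Then $g_k\cdot\infty=y_k\cdot n_k\in\Lambda$, and so
\begin{equation}\label{eq.third}
\pi_*\sigma_{g_k}\leq c\,\Leb .
\end{equation}

Let $y'_k$ be either of the sequences $y_k$ and $y_kw$, and put $\phi_k=g_k^{-1}y'_k$. Then $\phi_k=h_k\theta_k$, where $\theta_k$ is at distance $o(r_k)$ from the identity of $G$, and $h_k$ is $wu_k^{-1}$ or $wu_k^{-1}w$ respectively. The elements $h_k$ preserve $S$ and converge to some $h$. In the first case $h\cdot0\in U\setminus\{0\}$, and in the second $h\cdot0=0$.

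The maps $(v,u')\mapsto\pi(h_k\cdot(\exp(v)u'))$ are smooth near the origin of $\s\times U$. They converge smoothly there, and they vanish for $v=0$. Hence, uniformly for $n\in B_{\eps_k}\cap\pi^{-1}Q_{r_k}$,
\begin{equation}\label{eq.lin}
\pi(\phi_k\cdot n)=\Delta\,\pi(n)+o(r_k),
\end{equation}
where $\Delta\in\mathrm{GL}(\s)$ is the derivative of $h$ at $0$ normal to $S$.

We claim that $|\det\Delta|=|h'(0)|^\kappa$. Write $h=(h\cdot0)\,h_0$ with $h_0\in Ma_tN^-$, so that $|h'(0)|=e^t$. Left translation by $h\cdot0\in U$ preserves Haar measure on $N/U$. The derivative of $h_0$ at $0$ preserves $\g_1$. It acts by a similarity of ratio $e^t$ on $\g_1$, and by a similarity of ratio $e^{2t}$ on $(\g_1\oplus\g_2)/\g_1$. It also preserves $\mathfrak u=T_0S$, which lies in $\g_1$ or in $\g_2$. So its determinant has modulus $e^{Dt}$ on $\g_1\oplus\g_2$ and $e^{(D-\kappa)t}$ on $\mathfrak u$. This proves the claim.

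Fix $\eta>0$ such that $\Delta^{-1}Q_\eta\subset Q_1$ in both cases, and fix $\eta'<\eta$ with $|Q_{\eta'}|=\frac34|Q_\eta|$. Let
\[ O_k=B_{\eps_k}\cap\pi^{-1}(\Delta^{-1}Q_{\eta'r_k}). \]
By \eqref{eq.lin}, $\phi_k\cdot O_k\subset\pi^{-1}Q_{\eta r_k}$ for large $k$. By \eqref{eq.conf}, \eqref{eq.full}, the claim and the equality $\delta=\kappa$,
\[ \sigma_{g_k}(\phi_k\cdot O_k)=\big(|h'(0)|^\delta+o(1)\big)\,\sigma_{y'_k}(O_k)\geq\big(\tfrac34-o(1)\big)\,c\,|Q_{\eta r_k}|. \]
The sets $\phi_k\cdot O_k$ shrink to $h\cdot0$, so the two cases give disjoint sets. Adding their masses contradicts \eqref{eq.third}.
\end{proof}

\begin{lemma}\label{lem.proper}
For BR-almost every $g$, the restriction of $\pi$ to $\Lambda_g$ is proper.
\end{lemma}
\begin{proof}
Take $\eps$ from Lemma~\ref{lem.three}. Let $\mathcal R_\theta=\{v\in\s : |v_1|\leq\theta,\ |v_2|\leq1\}$, and let $F_L$ be the set of $x$ in the support of $\BMS$ such that
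\[ \sigma_x(B_L\cap\pi^{-1}\mathcal R_\theta)\geq(1-\eps)\,c\,|\mathcal R_\theta|\qquad\text{for all }\theta\leq1/L. \]

We first show that $\BMS(F_L)\to1$ as $L\to\infty$. Let $x$ satisfy $\pi_*\sigma_x=c\,\Leb$. Let $\rho_j$ be the density of $\pi_*(\sigma_x|_{B_j})$, and for $v_1\in V^\perp$ and integers $i,j\geq1$ put
\[ d_{i,j}(v_1)=\int_{|v_2|\leq i}\big(c-\rho_j(v_1+v_2)\big)\dd v_2 . \]
(There is no integration if $W^\perp=0$.) Almost every $v_1$ is a Lebesgue point of all the $d_{i,j}$ and satisfies $\lim_jd_{i,j}(v_1)=0$ for all $i$. This is therefore true of $v_1=\pi(n)_1$ for $\sigma_x$-almost every $n$.

Fix such an $n$. Left translation by $n$ acts on $\s\simeq N/U$ and preserves Lebesgue measure. For some $i$, it maps $\mathcal R_\theta$ into $\{v' : |v'_1-v_1|\leq\theta,\ |v'_2|\leq i\}$ for all $\theta\leq1$. If $nB_L\supset B_j$, it follows that
\[ c|\mathcal R_\theta|-\sigma_{xn}(B_L\cap\pi^{-1}\mathcal R_\theta)\leq\int_{|v'_1-v_1|\leq\theta}d_{i,j}(v'_1)\dd v'_1 . \]
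Choosing first $j$ and then $L$ large, we get $xn\in F_L$. Thus the $F_L$ exhaust $\BMS$.

Fix $L$ with $\BMS(F_L)>0.9$. We have $a_{-s}\cdot\mathcal R_{e^{-s}}=Q_{e^{-2s}}$. So if $s$ is large and $\Gamma ya_{-s}\in F_L$, then $y$ is $(\eps,e^{-2s})$-full.

By Birkhoff's theorem, for $\BMS$-almost every $x=\Gamma g$ and every large integer $t$, there is an integer $s\in[t/8,t/4]$ with
\[ xa_{t-s}\in F_L\qquad\text{and}\qquad xa_{t+s}w\in F_L. \]
Then $y=ga_t$ and $yw$ are both $(\eps,e^{-2s})$-full. By Lemma~\ref{lem.three}, every $n\in\Lambda_g$ with $e^t\leq|n|\leq e^{t+1}$ satisfies
\[ \|\pi(n)\|\geq e^t\|\pi(a_{-t}\cdot n)\|>\eps e^{t-2s}\geq\eps e^{t/2}. \]
So $\pi$ is proper on $\Lambda_g$ for BMS-almost every $g$. This property is $N$-invariant, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.crit}]
Let $\varphi\in C_c^\infty(\s)$ have integral $1$. By Lemma~\ref{lem.proper} there is $R$ such that $\Lambda_g\cap\mathrm{supp}(\varphi\circ\pi)\subset B_R$ for all $g$ in a set of positive BR measure. Choose $\psi\in C_c^\infty(N)$ equal to $\varphi\circ\pi$ on $B_R$, and put
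\[ \Phi(g)=\int\psi\dd\sigma_g\qquad(g\in G). \]
By Lemma~\ref{lem.leb}, $\Phi=c$ on a set of positive BR measure.

Define $\Psi(nma_t\nu)=e^{\delta t}\psi(n)$ on the open cell $NMAN^-$, and $\Psi=0$ elsewhere. Since $\psi$ has compact support, $\Psi$ is smooth on $G$. If $k_\xi\in K$ sends $0$ to $\xi$, the definition of $\sigma_g$ reads
\[ \Phi(g)=\int\Psi(g^{-1}k_\xi)\dd\mu(\xi). \]
In particular $\Phi$ is smooth.

The function $\Psi$ belongs to the spherical principal series formed by the functions with $\Psi(hma_t\nu)=e^{\delta t}\Psi(h)$. The Casimir operator $\mathcal C$ acts on this series by a scalar \cite[Chapter VIII]{Knapp}. Normalize $\mathcal C$ to induce the Laplacian of $\Hr$. The scalar is then the eigenvalue of $e^{\delta b_0(o,\,\cdot\,)}$, which is $\delta(\delta-D)$. The operator $\mathcal C$ commutes with translations on both sides and with inversion. Hence
\[ \mathcal C\Phi=\delta(\delta-D)\,\Phi . \]
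Lemma~\ref{lem.smooth}, applied to $\Phi-c$, gives $\mathcal C\Phi=0$ at almost every point of $\{\Phi=c\}$. Thus $\delta(\delta-D)c=0$. But $c>0$, and $0<\delta=\kappa<D$ because $U$ is non-trivial. This is the contradiction we wanted.
\end{proof}

\subsection{Dissipativity of the Burger--Roblin measure}

We return to an arbitrary $U$. We will bound the expected number of returns in terms of the kernel
\[ \mathcal K(n)=(1+|n_1|)^{-c_1}\,(1+|n_1|+|n_2|)^{-c_2}. \]

\begin{lemma}\label{lem.kernel}
For fixed $r>0$ and all $n\in N$,
\[ \int_M\int_{B_r}\int_U\one_{B_r}\big(u^{-1}b^{-1}(m\cdot n)\big)\dd u\dd b\dd m\ll\mathcal K(n). \]
\end{lemma}
\begin{proof}
The innermost integral is bounded, and it vanishes unless $m\cdot n\in bUB_r$. Suppose that $n=bub'$ with $b,b'\in B_r$, and write $n_1=X+X^\perp\in V\oplus V^\perp$. Then $X^\perp=O(1)$, $u_1=X+O(1)$, and $b'_1\equiv X^\perp-b_1$ modulo $V$. Since $[V,V]\subset W$,
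\[ n_2=u_2+\tfrac12[b_1-b'_1,X]+O(1)\equiv\ell X-\tfrac12[X^\perp,X]+[b_1,X]+O(1)\pmod W. \]
For a given $n$, this confines $[b_1,X]$ modulo $W$ to a set of bounded diameter. By Lemma~\ref{lem.known}.1, the admissible $b$ have measure $\ll(1+|n_1|)^{-c_2}$. Moreover there are none unless
\[ d(n_1,V)\ll1\qquad\text{and}\qquad d(n_2,W)\ll1+|n_1|. \]
By Lemma~\ref{lem.known}.2, the element $m\cdot n$ satisfies these two conditions with probability
\[ \ll(1+|n_1|)^{-c_1}\Big(\frac{1+|n_1|}{1+|n_1|+|n_2|}\Big)^{c_2}. \]
(If $q=1$, the second condition does not depend on $m$.) Multiplying the two bounds gives $\mathcal K(n)$.
\end{proof}

When $c_2>0$, the kernel is large where $n_2$ is small. The next lemma shows that such differences are rare.

\begin{lemma}\label{lem.fourier}
Let $q>0$, $s>0$ and $0<\tau\leq1$. Let $\nu$ be a measure on $B_4$ that gives mass at most $r^s$ to every Euclidean ball of $\g_1\oplus\g_2$ of radius $r\in[\tau,1]$. Then
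\[ (\nu\otimes\nu)\{(n,n') : |(n^{-1}n')_2|\leq\tau\}\ll\log(2/\tau)\,\tau^{\min(q,\,s-p/2)}. \]
\end{lemma}
\begin{proof}
We have $(n^{-1}n')_2=n'_2-n_2-\frac12[n_1,n'_1]$. Majorize the indicator of the unit ball of $\g_2$ by a non-negative function whose Fourier transform is bounded and supported in the unit ball. The quantity to estimate is then
\[ \ll\tau^q\int_{|\lambda|\leq1/\tau}|J(\lambda)|\dd\lambda,\qquad J(\lambda)=\iint e^{i\langle\lambda,(n^{-1}n')_2\rangle}\dd\nu(n)\dd\nu(n'). \]
Let $L\leq|\lambda|\leq2L$ with $1\leq L\leq1/\tau$. Let $\nu_\lambda$ be the projection to $\g_1$ of $e^{i\langle\lambda,n_2\rangle}\nu$, and put
\[ T_\lambda f(X)=\int_{\g_1}e^{-i\langle\lambda,[X,X']\rangle/2}f(X')\dd X'. \]
Then $J(\lambda)=\int T_\lambda\nu_\lambda\dd\overline{\nu_\lambda}$. By Lemma~\ref{lem.known}.1, the form $\langle\lambda,[\cdot,\cdot]\rangle$ is non-degenerate. By Plancherel's theorem, $T_\lambda$ has norm $\ll L^{-p/2}$ on $L^2(\g_1)$.

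Let $\psi$ be a real even Schwartz function on $\g_1$ whose Fourier transform has compact support and equals $1$ on a large ball. Put $f_\lambda=\nu_\lambda*L^p\psi(L\,\cdot)$. The bounded function $T_\lambda\nu_\lambda$ has its spectrum in a ball of radius $O(L)$, so $J(\lambda)=\int T_\lambda\nu_\lambda\,\overline{f_\lambda}\dd X$. On $|X|\leq5$ we have $T_\lambda\nu_\lambda=T_\lambda f_\lambda$, while $\int_{|X|>5}|f_\lambda|\ll L^{-q-1}$. Hence
\[ |J(\lambda)|\ll L^{-p/2}\|f_\lambda\|_2^2+L^{-q-1}. \]
By Plancherel's theorem and the hypothesis at scale $1/L$,
\[ \int_{|\lambda|\leq2L}\|f_\lambda\|_2^2\dd\lambda\ll\int_{|\zeta|\ll L}|\hat\nu(\zeta)|^2\dd\zeta\ll L^{p+q-s}. \]
Summing over dyadic $L\leq1/\tau$ gives the bound $\tau^q\big(1+\sum_LL^{p/2+q-s}\big)$, as required.
\end{proof}

\begin{proposition}\label{prop.moment}
Let $\eps_0>0$. The measure $\BR$ is exhausted by sets $\{h>0\}$, where $h\geq0$ is a Borel function satisfying, for all $R\geq1$,
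\[ \int h\,I_Rh\dd\BR\ll\begin{cases}1&\text{if }\delta<\kappa,\\R^{\delta-\kappa+\eps_0}&\text{if }\delta\geq\kappa.\end{cases} \]
\end{proposition}
\begin{proof}
Let $\eps>0$ be small and $\alpha=\min(\delta,p)$. The measure $\BMS$ is exhausted by $M$-invariant sets $E$ such that, uniformly for $x\in E$ and $R\geq1$:
\begin{itemize}
\item[(i)] $R^{\delta-\eps}\ll\sigma_x(B_R)\ll R^{\delta+\eps}$;
\item[(ii)] if $q>0$, then $\sigma^E_x\{n\in B_R : |n_1|\leq r\}\ll R^{\delta+\eps}(r/R)^\alpha$ for $1\leq r\leq R$;
\item[(iii)] if $q>0$ and $\delta<p$, then the set of $n$ with $xn\in E$ and $|n_1|\leq|n|^{1-\eps}$ is bounded.
\end{itemize}
Indeed, (i) is Lemma~\ref{lem.basic}.1. If $\delta\geq p=\kappa(Z)$, then $Z$ is ergodic by Corollary~\ref{cor.super} and Proposition~\ref{prop.crit}, and (ii) is Proposition~\ref{prop.Zerg}. If $\delta<p$, then $Z$ is not ergodic by Proposition~\ref{prop.Zerg}, and (iii) is Proposition~\ref{prop.Znon}. In that case (ii) follows from (i) and (iii), used with a smaller $\eps$.

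Fix such an $E$ and a radius $r_0$, and put $h(x)=\sigma^E_x(B_{r_0})$. The sets $\{h>0\}$ exhaust $\BR$. By \eqref{eq.mt2}, $M$-invariance and Lemma~\ref{lem.kernel},
\begin{align*}
\int h\,I_Rh\dd\BR&=\int_E\int_{B_{r_0}}I_Rh(xb)\dd b\dd\BMS(x)\\
&\ll\int_E\int_{B_{R+2r_0}}\mathcal K\dd\sigma^E_x\dd\BMS(x).
\end{align*}
By dyadic summation, it is enough to prove that
\begin{equation}\label{eq.shell}
\int_E\int_{B_{2R}\setminus B_R}\mathcal K\dd\sigma^E_x\dd\BMS(x)\ll R^{\beta+O(\eps)},
\end{equation}
where $\beta$ does not depend on $\eps$, is negative if $\delta<\kappa$, and equals $\delta-\kappa$ otherwise.

Consider first the part of the shell where $|n_1|\leq|n|^{1-\eps}$. It is empty if $q=0$. By (iii), it contributes nothing for large $R$ if $\delta<p$. In the remaining case, $|n_2|\geq R^2$ on it, and (ii) bounds its contribution by
\[ \sum_{r\text{ dyadic},\ 1\leq r\leq2R}r^{-c_1}R^{-2c_2}R^{\delta+\eps}(r/R)^p\ll R^{\delta-\kappa+2\eps}, \]
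since $c_1\leq p$.

On the rest of the shell,
\[ \mathcal K(n)\ll R^{-\kappa+O(\eps)}\,\omega(n),\qquad\omega(n)=(R^{-1}+R^{-2}|n_2|)^{-c_2}. \]
If $c_2=0$, then (i) gives \eqref{eq.shell} with $\beta=\delta-\kappa$. Suppose that $c_2>0$, and put $H(x)=\one_E(x)\int_{B_{2R}}\omega\dd\sigma^E_x$. By (i) and \eqref{eq.mt1},
\begin{align*}
R^{\delta-\eps}\int H\dd\BMS&\ll\iint_{B_R}H(xn)\dd\sigma_x(n)\dd\BMS(x)\\
&\leq\sup_{x\in E}\iint_{B_{4R}\times B_{4R}}\omega(n^{-1}n')\dd\sigma^E_x(n)\dd\sigma^E_x(n').
\end{align*}
For the last step, whenever the inner integral is non-zero we have moved $x$ to a point of $E\cap xB_R$.

Let $x\in E$, and let $\nu$ be the image of $R^{-\delta-\eps}\sigma^E_x|_{B_{4R}}$ under the dilation of ratio $1/R$. Take a Euclidean ball of radius $r\in[1/R,1]$ with positive $\nu$-measure. Its preimage is contained in
\[ n\,\{n' : |n'_1|\ll rR,\ |n'|\ll\sqrt r\,R\} \]
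for some $n$ with $xn\in E$. By (ii) at the point $xn$, the ball has $\nu$-measure $\ll r^s$, where $s=(\delta+\alpha)/2$.

We apply Lemma~\ref{lem.fourier} for dyadic $\tau\in[1/R,1]$. As $c_2\leq q$, the supremum above is $\ll R^{2\delta+\max(0,\,c_2+p/2-s)+O(\eps)}$. This gives \eqref{eq.shell} with
\[ \beta=\max(\delta-\kappa,\ \beta'),\qquad\beta'=\delta-c_1-c_2+p/2-s. \]

It remains to examine $\beta'$. Take a non-zero $\lambda\in W^\perp$. The space $V$ is isotropic for the symplectic form $\langle\lambda,[\cdot,\cdot]\rangle$, so $c_1\geq p/2$. If $\alpha=\delta$, then $\beta'=p/2-c_1-c_2<0$. If $\alpha=p$, then $\beta'=(\delta-\kappa)/2-c_1/2$. In both cases $\beta'<\max(0,\delta-\kappa)$, so $\beta$ has the required properties.
\end{proof}

\begin{corollary}
If $\delta<\kappa(U)$, then $U$ is totally dissipative and not ergodic.
\end{corollary}
\begin{proof}
Letting $R\to\infty$ in the proposition gives $I_Uh<\infty$ almost everywhere on $\{h>0\}$. By \eqref{eq.hopf}, $U$ is totally dissipative.

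Almost every orbit therefore spends a finite time in a neighbourhood of each compact set, and so it leaves that set. In particular almost every orbit is closed. If $\BR$ were ergodic, it would be carried by a single orbit. This is impossible, since $\mu$ has no atoms.
\end{proof}

\subsection{Return rate}

The following proposition completes the proof of the Main Theorem.

\begin{proposition}
Let $U$ be non-trivial with $\delta\geq\kappa$, and let $f\in L^1(\BR)$ be non-negative with positive integral. Then $I_Rf(x)=R^{\delta-\kappa+o(1)}$ for $\BR$-almost every $x$.
\end{proposition}
\begin{proof}
The upper and lower limits of $\log I_Rf/\log R$ are $U$-invariant, hence almost everywhere constant. So it suffices to bound each of them on a set of positive measure. By monotonicity we may restrict to dyadic $R$. Fix $\eps>0$.

For the upper limit, take $h$ from Proposition~\ref{prop.moment} with $\eps_0=\eps$. By the Borel--Cantelli lemma, there is a set $Y$ of positive measure on which $h$ is bounded below by a positive constant and $I_Rh\ll R^{\delta-\kappa+2\eps}$ uniformly. If $xu\in Y$ with $u\in U\cap B_R$, then $I_R\one_Y(x)\leq I_{2R}\one_Y(xu)$. Hence $I_R\one_Y\ll R^{\delta-\kappa+2\eps}$ everywhere, and
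\[ \int_YI_Rf\dd\BR=\int f\,I_R\one_Y\dd\BR\ll R^{\delta-\kappa+2\eps}. \]
A second use of Borel--Cantelli bounds the upper limit by $\delta-\kappa+3\eps$ almost everywhere on $Y$.

For the lower limit, choose $\eta>0$ such that $Y=\{f>\eta\}$ has positive measure, and let
\[ Y_R=\{x\in Y : I_R\one_Y(x)\leq R^{\delta-\kappa-2\eps}\}. \]
For any $x$, the set $\{n\in B_{R/2} : xn\in Y_R\}$ meets each coset $nU$ in measure at most $R^{\delta-\kappa-2\eps}$. Since $|\pi_U(B_R)|\ll R^\kappa$, its Haar measure is $\ll R^{\delta-2\eps}$. By \eqref{eq.mt2},
\[ \int_{Y_R}\sigma_x(B_{R/2})\dd\BR(x)\ll R^{\delta-2\eps}. \]
So the sum over dyadic $R$ of $\one_{Y_R}(x)\,\sigma_x(B_{R/2})\,R^{-\delta+\eps}$ is finite almost everywhere. By Lemma~\ref{lem.basic}.1, almost every $x\in Y$ belongs to only finitely many of the $Y_R$. The lower limit is therefore at least $\delta-\kappa-2\eps$.
\end{proof}

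\end{document}
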